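\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[text={6in,9in},centering]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\SW}{\mathcal{W}}
\newcommand{\SE}{\mathcal{E}}
\newcommand{\SD}{\mathcal{D}}
\newcommand{\BL}{\mathbf{L}}
\newcommand{\vn}[1]{\lVert#1\rVert}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\dv}{div}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem*{rmk}{Remark}

\title[The Hamiltonian Willmore flow of spheres]{A sharp convergence theorem for the Hamiltonian Willmore flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Hamiltonian Willmore flow, a sixth order gradient flow of the Willmore energy among Lagrangian surfaces in $\C^2$. Our main result is that every Lagrangian sphere with energy at most $16\pi$ flows for all time and converges to a Whitney sphere, and that $16\pi$ cannot be replaced by a larger number. The proof rests on a gap theorem, with optimal constant, for complete stationary surfaces. In particular, a Legendrian sphere in $\R^5$ whose Lagrangian projection has energy below $16\pi$ is unknotted.
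\end{abstract}

\keywords{Willmore energy, Lagrangian surface, Whitney sphere, higher order geometric flow, gap theorem}
\subjclass[2020]{53E40, 53D12, 53C42, 35J30}

\maketitle

\section{Introduction}

Let $f:\Sigma\to\C^2$ be a smooth Lagrangian immersion of a connected oriented surface. We shall work with two energies:
\begin{align*}
\SW(f)&=\frac14\int_\Sigma|H|^2d\mu,\text{ the Willmore energy, and}\\
\SE(f)&=\int_\Sigma|C^o|^2d\mu,\text{ the tracefree energy.}
\end{align*}
Here $H=J\nabla\theta$ is the mean curvature vector, $\theta$ is the Lagrangian angle, and $C^o$ is the tracefree part of the cubic form $C=\langle A(\cdot,\cdot),J\cdot\rangle$, where $A$ is the second fundamental form. Section 2 contains the details. For a sphere we have $\SW=\SE+8\pi$. The minimum $8\pi$ is attained exactly by the \emph{Whitney spheres}, the images of
\[
S^2\ni x\mapsto\frac{1+ix_3}{1+x_3^2}\,(x_1,x_2)
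\]
under unitary maps, dilations and translations.

The study of $\SW$ under the Lagrangian constraint began with Minicozzi \cite{M95}, whose conjecture on the minimising torus was recently proved by Lee and Yeon \cite{LY26}. Critical points under Hamiltonian variations are called \emph{Hamiltonian Willmore surfaces}, or \emph{HW surfaces}. By Lemma \ref{Lvar} they are the solutions of
\begin{equation}\label{EL}
\BL(f):=\dv\Big(\nabla\Delta\theta+C^o(\nabla\theta,\nabla\theta,\cdot)+\frac14|\nabla\theta|^2\nabla\theta\Big)=0.
\end{equation}
The Willmore flow need not keep a surface Lagrangian. Luo and Wang \cite{LW15} therefore introduced the \emph{HW flow}, which up to a constant rescaling of time is
\begin{equation}\label{flow}
\partial_tf=J\nabla\BL(f),
\end{equation}
and proved that it is well posed. Luo and Yin \cite{LYi20} did the same for a related flow. The long time behaviour of \eqref{flow} has remained open, to our knowledge even for initial data near a Whitney sphere. By contrast, Kuwert and Sch\"atzle \cite{KS01,KS02,KS04} showed that the Willmore flow takes spheres in $\R^3$ with energy at most $8\pi$ to round spheres, and Blatt \cite{B09} showed that this bound is optimal.

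Our main result settles the corresponding problem for Lagrangian spheres.

\begin{thm}\label{Tmain}
Suppose $f_0:S^2\to\C^2$ is a smooth Lagrangian immersion with
\[
\SW(f_0)\le16\pi.
\]
Then the HW flow starting at $f_0$ exists for all time and converges exponentially fast, in every $C^k$, to a Whitney sphere.

For every $\varepsilon>0$ there is a Lagrangian sphere with $\SW(f_0)<16\pi+\varepsilon$ whose flow, on its maximal interval $[0,T)$, $T\le\infty$, satisfies
\[
\limsup_{t\to T}\ \mu_t(S^2)\,\vn{A(t)}_\infty^2=\infty.
\]
\end{thm}

We do not decide whether $T$ is finite in the second statement. Blowups of the flow are complete HW surfaces, and we need to classify those with small energy. By a \emph{parabola} we mean a Lagrangian surface which, up to dilation, is congruent in $\R^4$ to the complex curve $\{(z,z^2)\}$. An example is $z\mapsto(z-\bar z^2,z^2+\bar z)$.

\begin{thm}\label{Tgap}
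Suppose $f:\Sigma\to\C^2$ is a complete HW surface with $\SE(f)<\infty$.
\begin{enumerate}
\item[(i)] If $\Sigma$ is simply connected, then $\SE(f)$ is an integer multiple of $4\pi$. If $\Sigma=S^2$, then $\SE(f)=0$ or $\SE(f)\ge16\pi$.
\item[(ii)] If $\SE(f)<8\pi$, then one of the following holds:
\begin{align*}
&\SE(f)=0\text{ and $f$ is a plane or a Whitney sphere;}\\
&\SE(f)=4\pi\text{ and $f$ is a parabola;}\\
&\SE(f)>4\pi\text{ and $f$ is an embedded torus.}
\end{align*}
\end{enumerate}
\end{thm}

Nothing is assumed about $H$, about properness, or about area growth.

\begin{rmk}
After a rotation of $\R^4$, the curve $\{(z,z^{k+1})\}$ is a minimal Lagrangian surface with $\SE=4\pi k$. So every multiple of $4\pi$ occurs in (i), and the constant $8\pi$ in (ii) is optimal.
\end{rmk}

Gap theorems which restrict only the tracefree curvature go back to \cite{KS01}, and were obtained for constrained Willmore operators by McCoy and Wheeler \cite{MW13}. Luo and Wang \cite{LW15} proved a gap theorem for HW surfaces under a non-explicit smallness assumption. Zhang \cite{Z19} and Luo and Yin \cite{LYi20} proved non-explicit gap theorems for the Whitney sphere among solutions of other equations. Castro and Urbano \cite{CU01} showed that it is the only Lagrangian sphere solving the unconstrained Willmore equation.

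The work closest to Theorem \ref{Tgap} is that of S.~H.~Wang \cite{W07}. Following Bryant \cite{Br84}, he found holomorphic quartic and sextic differentials on Legendrian Willmore surfaces, and used them to describe all closed HW spheres. The functions $\Phi$ and $\Psi$ of Section 3 are his differentials written in a chart. What is new in Theorem \ref{Tgap} is the non-compact case, which is the one relevant to singularities.

The first part of Theorem \ref{Tmain} has a consequence of F\'ary--Milnor type. A Lagrangian sphere lifts to a Legendrian sphere in $\C^2\times\R$, and the lift of a Whitney sphere is the standard Legendrian unknot. Embedded Legendrian spheres in $\R^5$ fall into infinitely many Legendrian isotopy classes \cite{EES05}.

\begin{cor}\label{Cknot}
If $f:S^2\to\C^2$ is a Lagrangian immersion with $\SW(f)<16\pi$, then its Legendrian lift is embedded and is Legendrian isotopic to the standard unknot.
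\end{cor}

We follow the scheme of \cite{KS01,KS04}: blow up, and then classify the limit. A local integral estimate at the end of a complete HW surface shows that $\Phi$ and $\Psi$ decay, and hence vanish. This reduces \eqref{EL} to Liouville's equation, with no need to remove the singularity at infinity. The resulting gap of $4\pi$ would give Theorem \ref{Tmain} only up to energy $12\pi$. To reach $16\pi$ we show that a parabola, although it has no Willmore energy, can only form on spheres of energy at least $16\pi$.

Section 2 fixes notation and collects the basic identities. Section 3 contains the local estimates and the proof of Theorem \ref{Tgap}. Section 4 treats the flow, and Section 5 proves Theorem \ref{Tmain} and Corollary \ref{Cknot}. Two computations are deferred to Appendix A.

\section{Preliminaries}

We write $(\cdot,\cdot)$ for the Hermitian product of $\C^2$, linear in the first entry, $\langle\cdot,\cdot\rangle$ for its real part, and $J$ for multiplication by $i$. An immersion $f$ is Lagrangian if $(f_j,f_k)=g_{jk}$ is real, where $f_j=\partial_jf$. The tensors $C$ and $\nabla C$ are then totally symmetric, and
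\[
\nabla_j\nabla_kf=iC_{jk}{}^{l}f_l .
\]
The Lagrangian angle is defined by $\det(f_1,f_2)=e^{i\theta}\sqrt{\det g}$. It satisfies $\theta_j=g^{kl}C_{jkl}$, and
\[
C_{jkl}=C^o_{jkl}+\tfrac14(g_{jk}\theta_l+g_{kl}\theta_j+g_{lj}\theta_k).
\]
The Gauss equation gives
\begin{equation}\label{gauss}
|A|^2=|C|^2=|C^o|^2+\tfrac34|H|^2,\qquad K=\tfrac18|H|^2-\tfrac12|C^o|^2 .
\end{equation}
We write $\nabla_{(k)}$ for the $k$-th covariant derivative, and $S*T$ for a linear combination of contractions of $S\otimes T$ with universal coefficients.

We use the following known results.
\begin{enumerate}
\item[(a)] If $C^o\equiv0$, then $f$ is an open part of a plane or of a Whitney sphere \cite{CU93,RU98}. If $H\equiv0$, then $f$ is holomorphic for some orthogonal complex structure on $\R^4$ \cite{CM87}.
\item[(b)] A complete non-compact surface on which the negative part of $K$ is integrable has $K\in L^1$, and is conformally a closed surface with finitely many punctures \cite{Hu57}. Suppose it is immersed in $\R^4$ with $\int|A|^2d\mu<\infty$. Then in a conformal coordinate $z\to\infty$ at the $\nu$-th end, its metric $e^{2u}|dz|^2$ satisfies
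\[
u=(m_\nu-1)\log|z|+O(1)
\]
for an integer $m_\nu\ge1$, and $\int K\,d\mu=2\pi(\chi(\Sigma)-\sum_\nu m_\nu)$ \cite[Section 4.2]{MS95}.
\item[(c)] Every closed Lagrangian immersion is the initial value of a unique maximal smooth solution of \eqref{flow}, and this solution is Lagrangian \cite{LW15}.
\item[(d)] Smooth solutions of analytic elliptic equations are analytic \cite{Mo58}. For the potential of a Lagrangian graph, \eqref{EL} is such an equation, with principal part $(g^{jk}\partial_j\partial_k)^3$. So HW surfaces are real analytic in isothermal coordinates.
\end{enumerate}

\begin{lem}\label{Lvar}
Suppose $\partial_tf=J\nabla\psi$, with $\psi$ compactly supported. Then
\[
\partial_tg_{jk}=-2C_{jkl}\nabla^l\psi,\qquad\partial_t\theta=\Delta\psi,\qquad\partial_tC=\nabla_{(3)}\psi+C*C*\nabla\psi,
\]
and
\[
\frac d{dt}\SW(f)=-\frac12\int_\Sigma\psi\,\BL(f)\,d\mu .
\]
\end{lem}
\begin{proof}
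We have $\partial_tf_j=(i\nabla_j\nabla^l\psi-C_{jk}{}^l\nabla^k\psi)f_l$. Inserting this into $g_{jk}=(f_j,f_k)$, $\theta=\arg\det(f_1,f_2)$ and $C_{jkl}=\Im(\partial_j\partial_kf,f_l)$ gives the first three formulae. Consequently
\[
\frac d{dt}\SW=\frac12\int_\Sigma\Big(\langle\nabla\theta,\nabla\Delta\psi\rangle+C(\nabla\theta,\nabla\theta,\nabla\psi)-\frac12|\nabla\theta|^2\langle\nabla\theta,\nabla\psi\rangle\Big)d\mu .
\]
The middle term equals $C^o(\nabla\theta,\nabla\theta,\nabla\psi)+\frac34|\nabla\theta|^2\langle\nabla\theta,\nabla\psi\rangle$. Integration by parts finishes the proof.
\end{proof}

Now let $z$ be an isothermal coordinate, with $g=e^{2u}|dz|^2$. We put $w=\bar z$, denote partial derivatives by subscripts, and define
\[
\kappa=2ie^{-2u}C(\partial_z,\partial_z,\partial_z),\qquad\sigma=-\bar\kappa,\qquad a=\tfrac i2\theta_z,\qquad b=\tfrac i2\theta_w=-\bar a .
\]
Then $a_w=b_z$, $|C^o|^2=4e^{-2u}|\kappa|^2$, $|H|^2=16e^{-2u}|a|^2$, and
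\[
f_{zz}=(2u_z+a)f_z+\kappa f_w,\qquad f_{zw}=bf_z+af_w,\qquad f_{ww}=\sigma f_z+(2u_w+b)f_w .
\]
The compatibility conditions are the Gauss and Codazzi equations
\begin{gather}
2u_{zw}=ab-\kappa\sigma,\label{G}\\
\kappa_w+2u_w\kappa=a_z-2u_za,\qquad\sigma_z+2u_z\sigma=b_w-2u_wb.\label{Cod}
\end{gather}
Set
\[
S=\tfrac12b^2+\sigma a,\qquad V=2u_w^2-2u_{ww}+S,
\]
and define
\[
\SD_fk=e^{-4u}\big(k_{www}-2Vk_w-V_wk\big).
\]
Expanding the right hand side below shows that
\begin{equation}\label{cov}
e^{4u}\SD_fk=(\partial_w-2u_w)\partial_w(\partial_w+2u_w)k-2S(k_w+2u_wk)-(S_w-4u_wS)k .
\end{equation}
Every derivative in \eqref{cov} is covariant when $k$ transforms like $\kappa$. Hence $\SD_f$ is a globally defined elliptic operator of third order. It takes cubic differentials $e^{2u}k\,dz^3$ to complex functions, and its coefficients are built from $g$, $C$ and $\nabla C$.

\begin{lem}\label{Lconf}
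Every Lagrangian immersion satisfies
\begin{equation}\label{proj}
V_z=2\sigma\kappa_w+\kappa\sigma_w,\qquad\SD_f\kappa=\tfrac i{32}\BL(f).
\end{equation}
\end{lem}

The proof is in Appendix A. For $\BL(f)=0$, the system \eqref{proj} is formally that of projectively minimal surfaces; see \cite{F00}.

Finally, the form $(df,f)$ is closed. If $\Sigma$ is simply connected, there is therefore a function $\zeta$, unique up to an imaginary constant, with
\[
d\zeta=(df,f),\qquad\Re\zeta=\tfrac12|f|^2 .
\]
The map $(f,\Im\zeta)$ is the Legendrian lift of $f$. The next identity expresses how $\theta$ changes under the CR inversion $f\mapsto f/\zeta$ used in \cite{W07}. Related monotonicity formulae appear in \cite{SW01,R24}.

\begin{lem}\label{Lmono}
Where $\zeta\ne0$, write $\log\zeta=\ell+i\vartheta$. Then
\begin{equation}\label{mono}
\tfrac14|H|^2+2\Delta\ell=\tfrac14|\nabla\theta-4\nabla\vartheta|^2 .
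\end{equation}
\end{lem}
\begin{proof}
An orthonormal tangent frame is a unitary basis of $\C^2$, so $|\nabla\zeta|^2=|f|^2=2\Re\zeta$. This says that $\Re(2/\zeta)=|\nabla\ell|^2+|\nabla\vartheta|^2$. Moreover $\Delta\zeta=i\,g^{jk}\theta_j\zeta_k+2$. Taking the real part of $\Delta\log\zeta$ gives
\[
\Delta\ell=-\langle\nabla\theta,\nabla\vartheta\rangle+\Re\frac2\zeta-|\nabla\ell|^2+|\nabla\vartheta|^2=-\langle\nabla\theta,\nabla\vartheta\rangle+2|\nabla\vartheta|^2,
\]
which is \eqref{mono}.
\end{proof}

\section{Control of complete stationary surfaces}

In this section, derivatives and norms are those of the flat metric $|dz|^2$, and $D_r$ is the disc of radius $r$ about the origin. The quantity to be controlled is
\[
U=(u_z,a,\kappa).
\]
Its $L^2$ norm is unchanged when the coordinate is translated and dilated.

\begin{lem}\label{Leps}
There are absolute constants $\varepsilon_0>0$ and $c$ with the following property. If $f$ is a conformal HW immersion of $\overline{D_1}$ and $\vn{U}_{L^2(D_1)}\le\varepsilon_0$, then
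\[
\vn{U}_{H^3(D_{1/2})}\le c\vn{U}_{L^2(D_1)}.
\]
\end{lem}
\begin{proof}
Call \emph{admissible} a product of $n\ge2$ factors $\nabla^{j_\nu}U$ or $\nabla^{j_\nu}\bar U$ with $\sum_\nu(j_\nu+1)=4$. By \eqref{proj}, $\partial_w^3\kappa$ is a sum of admissible products. Applying $\partial_w^2$ to \eqref{G} and to the first equation in \eqref{Cod}, we see that the same is true of $\partial_w^3u_z$ and $\partial_w^2\partial_za$.

Put $\varepsilon=\vn{U}_{L^2(D_1)}$ and $h(s)=\vn{U}_{H^3(D_s)}$. For $\frac12\le s\le1$ and $j\le2$, the Gagliardo--Nirenberg inequalities give
\[
\vn{\nabla^jU}_{L^{8/(j+1)}(D_s)}\le c\,\varepsilon^{\frac{3-j}4}h(s)^{\frac{j+1}4},\qquad
\vn{\nabla^jU}_{L^2(D_s)}\le c\,\varepsilon^{\frac{3-j}3}h(s)^{\frac j3}.
\]
By H\"older's inequality, an admissible product has $L^2(D_s)$ norm at most $c\,\varepsilon^{n-1}h(s)\le c\,\varepsilon h(s)$.

For $\frac12\le r<s\le1$, take $\gamma\in C_c^\infty(D_s)$ with $\gamma=1$ on $D_r$ and $|\nabla^j\gamma|\le c(s-r)^{-j}$ for $j\le3$. The symbols of $\partial_w^3$ and $\partial_w^2\partial_z$ both have modulus $|\xi|^3/8$. Applying Plancherel's theorem to $\gamma U$, and then Young's inequality, we find
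\[
h(r)\le c\,\varepsilon h(s)+c\sum_{j=0}^2(s-r)^{j-3}\varepsilon^{\frac{3-j}3}h(s)^{\frac j3}\le\frac12h(s)+\frac{c\,\varepsilon}{(s-r)^3},
\]
provided $\varepsilon_0$ is small. The standard iteration lemma \cite[Lemma 6.1]{G03} gives $h(\frac12)\le c\,\varepsilon$.
\end{proof}

In the next three statements we assume that
\begin{equation}\label{hyp}
\begin{gathered}
f:\C\to\C^2\text{ is a conformal HW immersion with }\int|A|^2d\mu<\infty,\\
\text{and }u=(m-1)\log|z|+O(1)\text{ as }z\to\infty\text{ for some }m\in\mathbb Z .
\end{gathered}
\end{equation}
This covers HW spheres with a point removed, for which $m=-1$.

\begin{cor}\label{Cdecay}
Assume \eqref{hyp}. There is a $\delta>0$ such that, with $\rho=\delta|z_0|$, the functions $\rho\,U(z_0+\rho\,\cdot)$ are bounded in $H^3(D_{1/2})$ as $z_0\to\infty$. Furthermore
\begin{equation}\label{asym}
|z|^2|\nabla\kappa|\to0\quad\text{and}\quad\bar z^2V\to\tfrac12(m^2-1)\qquad\text{as }z\to\infty .
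\end{equation}
\end{cor}
\begin{proof}
Both $a$ and $\kappa$ lie in $L^2(\C)$. On $\{|z|>1\}$ the function $v=u-(m-1)\log|z|$ is bounded, and $\Delta v\in L^1$ by \eqref{G}. For cutoff functions $\gamma$ supported in this set,
\[
\int|\nabla v|^2\gamma^2\le2\vn{v}_\infty\vn{\Delta v}_1+4\vn{v}_\infty^2\int|\nabla\gamma|^2 .
\]
We can take $\gamma=1$ on $\{2\le|z|\le R\}$ with $\int|\nabla\gamma|^2$ bounded independently of $R$. So $\nabla v$ is square integrable near infinity.

Thus $U-U_0$ is square integrable near infinity, where $U_0=(\frac{m-1}{2z},0,0)$. The $L^2$ norm of $U_0$ on the disc $|z-z_0|<\rho$ is at most $c|m-1|\delta$. Lemma \ref{Leps} therefore applies for small $\delta$ and large $|z_0|$, which proves the first claim.

The rescalings of $U-U_0$ are bounded in $H^3$ and tend to zero in $L^2$, so they tend to zero in $C^1$. This gives \eqref{asym}.
\end{proof}

\begin{prop}\label{Pliou}
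Assume \eqref{hyp}. Then
\begin{equation}\label{liou}
2\kappa\kappa_{ww}-\kappa_w^2=2V\kappa^2,\qquad\kappa\kappa_{zw}-\kappa_z\kappa_w=-\kappa^2|\kappa|^2 .
\end{equation}
\end{prop}
\begin{proof}
For $x,y\in\C^3$ set
\[
B(x,y)=x_1y_3+x_3y_1-x_2y_2,\qquad Nx=(x_2,\ x_3+Vx_1,\ Vx_2),
\]
and note that $B(Nx,x)=0$. Let $\xi=(\kappa,\kappa_w,\kappa_{ww}-V\kappa)$. The equation $\SD_f\kappa=0$ says that $\xi_w=N\xi$. Hence
\[
\Phi=B(\xi,\xi)
\]
is holomorphic. Corollary \ref{Cdecay} and the mean value property give $|\Phi(z)|\le c|z|^{-4}$. So $\Phi\equiv0$, which is the first equation in \eqref{liou}.

Next let $\eta=\xi_z-\kappa\sigma\,(0,\xi_1,\xi_2)$. Then $B(\xi,\eta)=\frac12\Phi_z=0$. By \eqref{proj} we have $\kappa V_z=(\kappa^2\sigma)_w$ and $V_z-(\kappa\sigma)_w=\sigma\xi_2$. Using also $\xi_2^2=2\kappa\xi_3$, we compute
\begin{align*}
(\eta_1)_w&=\eta_2+\kappa\sigma\xi_1,\\
(\eta_2)_w&=(\xi_3+V\xi_1)_z-(\kappa^2\sigma)_w=\eta_3+V\eta_1+\kappa\sigma\xi_2,\\
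(\eta_3)_w&=(V\xi_2)_z-(\kappa\sigma\xi_2)_w=V\eta_2+\sigma\xi_2^2-\kappa\sigma\xi_3=V\eta_2+\kappa\sigma\xi_3 .
\end{align*}
That is, $\eta_w=N\eta+\kappa\sigma\xi$. It follows that
\[
\Psi=B(\eta,\eta)
\]
is holomorphic as well. After rescaling as in Corollary \ref{Cdecay}, $\eta$ is bounded in $L^2(D_{1/2})$. Thus $|\Psi(z)|\le c|z|^{-6}$, and $\Psi\equiv0$.

Finally, $B(\xi,\xi)=B(\xi,\eta)=0$ implies $\kappa^2\Psi=-(\xi_1\eta_2-\xi_2\eta_1)^2$. Since
\[
\xi_1\eta_2-\xi_2\eta_1=\kappa\kappa_{zw}-\kappa_z\kappa_w+\kappa^2|\kappa|^2,
\]
the second equation follows.
\end{proof}

\begin{prop}\label{Prat}
Assume \eqref{hyp} and $\kappa\not\equiv0$. At each zero $z_0$, the leading Taylor term of $\kappa$ is a multiple of $(z-z_0)^j(\bar z-\bar z_0)^l$ for some $j,l\ge0$. There is a non-constant rational function $G$ with
\[
|\kappa|=\frac{|G'|}{1+|G|^2},\qquad\SE(f)=4\pi\deg G .
\]
If $\deg G=1$, then $m^2=4$.
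\end{prop}
\begin{proof}
Take $z_0=0$. By (d), $\kappa$ has a non-zero homogeneous leading term $\kappa^0$. The lowest order part of the second equation in \eqref{liou} reads $(\log\kappa^0)_{zw}=0$. So $\kappa^0$ is the product of a function of $z$ and a function of $w$, and is therefore a monomial. In particular the zeros of $\kappa$ are isolated.

Away from the zeros, $(\log\kappa)_{zw}=-|\kappa|^2$. Hence $\arg\kappa$ is harmonic and the metric $|\kappa|^2|dz|^2$ has curvature $4$. Near a puncture where such a metric has finite area, it takes the form
\[
\frac{\alpha^2|\tilde z|^{2\alpha-2}}{(1+|\tilde z|^{2\alpha})^2}|d\tilde z|^2,\qquad\alpha>0,
\]
in a suitable holomorphic coordinate $\tilde z$ \cite[Proposition 4]{Br87}. At a zero of $\kappa$, $\alpha=j+l+1$ is an integer. So near every point of $\C$ the metric is the pull-back of $(1+|G|^2)^{-2}|dG|^2$ by a meromorphic function $G$, which is unique up to a rotation of the sphere.

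By the monodromy theorem $G$ is defined on all of $\C$. The area it covers is $\frac14\SE(f)<\infty$, so by Picard's theorem $G$ is rational. The target sphere has area $\pi$, which gives the formula for $\SE(f)$.

Suppose $\deg G=1$. After a rotation of the sphere and an affine change of $z$, we have $G=z$. Then $\kappa=e^{i\phi}(1+|z|^2)^{-1}$ with $\phi$ harmonic on $\C$. By \eqref{asym}, $\nabla\phi\to0$ at infinity, so $\phi$ is constant. The first equation in \eqref{liou} now gives $V=\frac32z^2(1+|z|^2)^{-2}$. Comparing with \eqref{asym} yields $m^2-1=3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Tgap}]
If $\SE(f)=0$ we apply (a), so assume $\SE(f)>0$.

Suppose first that $\Sigma=S^2$. Remove a point where $C^o\ne0$ and apply Proposition \ref{Prat}. Since $|\kappa|^2|dz|^2=\frac14|C^o|^2g$, the map $G$ is unbranched at infinity, and its branching order at a zero of $\kappa$ is $j+l$. The cubic differential $e^{2u}\kappa\,dz^3$ has index $j-l$ at such a zero, and these indices sum to $-6$. The Riemann--Hurwitz formula gives
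\[
2\deg G-2=\sum(j+l)\ge6,
\]
so $\SE(f)\ge16\pi$.

If $\Sigma$ is closed of genus $p\ge1$, then $\SE(f)=\SW(f)+8\pi(p-1)$ by \eqref{gauss}, and $\SW(f)>4\pi$ by Willmore's inequality. So $\SE(f)<8\pi$ forces $p=1$ and $\SW(f)<8\pi$. In that case $f$ is an embedding by \cite{LY82}.

Now suppose that $\Sigma$ is not compact. By \eqref{gauss}, $K\ge-\frac12|C^o|^2$. So $K\in L^1$ by (b), and $\int|A|^2d\mu<\infty$ by \eqref{gauss} again. Therefore
\begin{equation}\label{GB}
\SE(f)=\SW(f)+4\pi\Big(\sum_\nu m_\nu-\chi(\Sigma)\Big).
\end{equation}
If $\Sigma$ is simply connected, then \eqref{hyp} holds with $m\ge1$, and Proposition \ref{Prat} completes the proof of (i). If it is not, then $\Sigma$ has two or more ends or has positive genus, and \eqref{GB} gives $\SE(f)\ge8\pi$.

Only the case $\SE(f)=4\pi$ of (ii) remains. Here $\deg G=1$, so $m=2$, and \eqref{GB} shows that $H\equiv0$. By (a), $f$ is an entire holomorphic curve. Its derivative grows linearly, so $f=v_2z^2+v_1z+v_0$. The vectors $v_1$ and $v_2$ are independent because $f$ is an immersion, and translating $z$ makes them orthogonal. Thus $f$ is a parabola.
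\end{proof}

\begin{rmk}
In the normalisation of \cite{W07}, HW spheres have energy $\frac12\SE=4\pi k$. The value $k=1$, which is included in the list announced in the introduction of that paper, is excluded by the index count above.
\end{rmk}

\section{Control of the flow}

Throughout this section $f:S^2\times[0,T)\to\C^2$ is a maximal solution of \eqref{flow}, with arbitrary initial energy. Norms are again taken in the induced metric. We write
\[
M(t)=\vn{A(t)}_\infty,\qquad Q_k(t)=\int_{S^2}|\nabla_{(k)}C|^2d\mu .
\]
By Lemma \ref{Lvar} and \eqref{gauss},
\begin{equation}\label{diss}
\frac d{dt}\SW=\frac d{dt}\SE=-\frac12\int_{S^2}\BL^2d\mu,\qquad24\pi\le Q_0=4\SW-8\pi\le Q_0(0).
\end{equation}
The flow is invariant under $f\mapsto r^{-1}f(\cdot,r^6t)$.

\begin{lem}\label{Lest}
For each $k\ge1$ there is a constant $c_k$, and there is an absolute constant $c$, such that
\[
\frac d{dt}Q_k+Q_{k+3}\le c_kM^{2k+6}Q_0,\qquad\frac d{dt}\mu_t(S^2)\le cM^4Q_0 .
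\]
\end{lem}
\begin{proof}
Let $P_n^s$ denote a sum of terms $\nabla_{(j_1)}C*\dots*\nabla_{(j_n)}C$ with $j_1+\dots+j_n=s$. The curvature tensor has the form $C*C$. So the symmetry of $\nabla C$ gives Simons' identity $\Delta C=\nabla_{(3)}\theta+P_3^0$, and commuting derivatives gives $\nabla_{(3)}\Delta^2\theta=\Delta^3C+P_3^4$.

Since $\BL=\Delta^2\theta+P_3^1$, Lemma \ref{Lvar} shows that $\partial_tg=P_2^4+P_4^2$ and, by induction on $k$, that
\[
\partial_t\nabla_{(k)}C=\Delta^3\nabla_{(k)}C+P_3^{k+4}+P_5^{k+2}.
\]
Test this with $\nabla_{(k)}C$, integrate by parts and commute derivatives to obtain
\[
\frac d{dt}Q_k+2Q_{k+3}=\int_{S^2}\big(P_4^{2k+4}+P_6^{2k+2}\big)d\mu .
\]
After further integration by parts, no factor in an integral of type $P_n^{2s}$ carries more than $s$ derivatives.

Hamilton's interpolation inequalities \cite[Section 12]{H82} hold on a closed manifold with constants independent of the metric. For a tensor $Z$ and $1\le j\le s$ they read
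\begin{equation}\label{ham}
\vn{\nabla_{(j)}Z}_{2s/j}\le c\vn{Z}_\infty^{1-j/s}\vn{\nabla_{(s)}Z}_2^{j/s},\qquad
\vn{\nabla_{(j)}Z}_2\le c\vn{Z}_2^{1-j/s}\vn{\nabla_{(s)}Z}_2^{j/s}.
\end{equation}
The first, with H\"older's inequality, bounds the integral above by $c(M^2Q_{k+2}+M^4Q_{k+1})$. The second, with Young's inequality, bounds this in turn by $Q_{k+3}+c_kM^{2k+6}Q_0$.

For the area, write $\BL=\dv(\nabla\Delta\theta+X)$ with $|X|\le c|A|^3$. Then
\[
\frac d{dt}\mu_t(S^2)=\int_{S^2}\BL\,\Delta\theta\,d\mu=-\int_{S^2}\langle\nabla\Delta\theta+X,\nabla\Delta\theta\rangle d\mu\le\frac14\int_{S^2}|X|^2d\mu .\qedhere
\]
\end{proof}

\begin{cor}\label{Csmooth}
If $M\le2$ on $[t-\tau,t]$, then $Q_k(t)$ and $\vn{\nabla_{(k)}C(t)}_\infty$ are bounded in terms of $k$, $\tau$ and $\SW(f_0)$. If $T<\infty$, then $M$ is unbounded on $[0,T)$.
\end{cor}
\begin{proof}
By Lemma \ref{Lest} and \eqref{ham} we have $\frac d{dt}Q_k\le c-c^{-1}Q_k^{1+3/k}$. This bounds $Q_k(t)$ regardless of the value of $Q_k(t-\tau)$.

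As $|A|\le2$, each point has a neighbourhood which is a graph of slope at most one over a disc of fixed radius. The Sobolev inequalities on this disc, applied to $|Z|$ and $|\nabla Z|$, give
\begin{equation}\label{sob}
\vn{Z}_\infty\le c\big(\vn{Z}_2+\vn{\nabla Z}_2+\vn{\nabla_{(2)}Z}_2\big)
\end{equation}
for every tensor $Z$. The pointwise bounds follow.

Suppose $T<\infty$ and $M$ is bounded. After rescaling, the first part bounds all covariant derivatives of $\partial_tf$ and $\partial_tg$. As in \cite[Section 14]{H82}, $f(t)$ then converges smoothly to a Lagrangian immersion as $t\to T$. By (c) this contradicts the maximality of $T$.
\end{proof}

\begin{prop}\label{Pblow}
There are $\tau>0$, times $t_j\to T$, radii $r_j>0$ and points $x_j\in\C^2$ with the following properties. The flows
\[
f_j(t)=r_j^{-1}\big(f(t_j+r_j^6t)-x_j\big)
\]
are defined and satisfy $M\le2$ on $[-\tau,0]$. The immersions $f_j(0)$ converge smoothly, in the pointed sense, to a complete connected orientable HW surface $\hat f:\hat\Sigma\to\C^2$ with $\max|A|=1$. If $\hat\Sigma$ is compact, it is a sphere and $\SW(\hat f)=\lim_{t\to T}\SW(f(t))$.
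\end{prop}
\begin{proof}
We claim that there is a $\tau>0$ such that, for every $s<T$,
\[
\sup_{s<t<T}(t-s)M(t)^6>2\tau .
\]
For $T<\infty$ this follows from Corollary \ref{Csmooth}. If $T=\infty$ and the claim fails at $s$, then Lemma \ref{Lest} gives
\[
\mu_t(S^2)\le\mu_s(S^2)+3c\,Q_0(0)(2\tau)^{2/3}(t-s)^{1/3}.
\]
Letting $t\to\infty$ in $24\pi\le M(t)^2\mu_t(S^2)$, we find $24\pi\le6c\,Q_0(0)\tau$. This is false for small $\tau$, which proves the claim.

Take $s_j\to T$. Let $t_j$ maximise $(t-s_j)M(t)^6$ on a compact interval $[s_j,s_j']\subset[0,T)$ on which the maximum exceeds $2\tau$, and put $r_j=1/M(t_j)$. On the second half of $[s_j,t_j]$, which has length at least $\tau r_j^6$, we have $M^6\le2r_j^{-6}$. Let $x_j$ be the image of a point where $|A(t_j)|$ is largest, and use that point as base point.

By Corollary \ref{Csmooth}, all derivatives of the curvature of $f_j$ are bounded in $L^2$ and $L^\infty$ on $[-\frac\tau2,0]$, uniformly in $j$. Hence $\frac d{dt}\int\BL(f_j)^2d\mu$ is uniformly bounded there. On the other hand, by \eqref{diss},
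\[
\int_{-\tau}^0\int_{S^2}\BL(f_j)^2d\mu\,dt\le2\big(\SW(f(s_j))-\SW(f(t_j))\big)\to0 .
\]
Therefore $\vn{\BL(f_j(0))}_2\to0$.

The bound on $A$ gives a lower bound for the injectivity radius. We apply the Cheeger--Gromov theorem \cite{H95} to the metrics and the Arzel\`a--Ascoli theorem to the maps. This yields a subsequence, an exhaustion $\Omega_j$ of a complete connected surface $\hat\Sigma$, and embeddings $\phi_j:\Omega_j\to S^2$ such that $f_j(0)\circ\phi_j\to\hat f$ smoothly on compact sets. The limit is orientable and Lagrangian, and $\BL(\hat f)=0$. If $\hat\Sigma$ is compact, the $\phi_j$ are eventually diffeomorphisms, which gives the last statement.
\end{proof}

\begin{lem}\label{Lloj}
Suppose $\hat f:S^2\to\C^2$ is a Whitney sphere. There are $\delta,c>0$ such that every smooth Lagrangian immersion $h:S^2\to\C^2$ with $\vn{h-\hat f}_{C^4}\le\delta$ satisfies
\[
\SE(h)\le c\int_{S^2}\BL(h)^2d\mu .
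\]
\end{lem}
\begin{proof}
We first show that $\SD_{\hat f}$ is injective. Remove a point and use a conformal coordinate $z\in\C$. Since $\kappa=0$, the function $V$ is antiholomorphic by \eqref{proj}. It therefore vanishes, by \eqref{asym} with $m=-1$. An element of the kernel thus satisfies $k_{www}=0$ on $\C$, and $k=O(|z|^{-2})$ because $e^{-u}|k|$ is bounded. A bounded solution of $k_{www}=0$ is a polynomial, as one sees by taking Fourier transforms. Hence $k=0$.

Ellipticity now gives $\vn{k}_{H^3}\le c\vn{\SD_{\hat f}k}_2$. For $h$ near $\hat f$, identify the two bundles of cubic differentials using the positive square root of $g_{\hat f}^{-1}g_h$. By \eqref{cov}, the coefficients of $\SD_h$ then tend uniformly to those of $\SD_{\hat f}$ as $h\to\hat f$ in $C^4$. So the estimate holds for $\SD_h$, with a uniform constant, when $\delta$ is small. We apply it to the cubic differential of $h$ and use \eqref{proj}.
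\end{proof}

\section{Proof of the main result}

Suppose $\SW(f_0)\le16\pi$. By Theorem \ref{Tgap}(i), no HW sphere has $\SW=16\pi$. So \eqref{diss} implies
\[
\SW_\infty:=\lim_{t\to T}\SW(f(t))<16\pi .
\]
Let $\hat f$ be the limit given by Proposition \ref{Pblow}. By Fatou's lemma, $\SE(\hat f)\le\SW_\infty-8\pi<8\pi$. Since $\hat f$ is neither a plane nor a torus, Theorem \ref{Tgap} shows that it is a parabola or a Whitney sphere.

\subsection*{The limit is not a parabola}
Assume that it is. After translating by a generic fixed vector, neither $\hat f$ nor any $f_j(0)$ passes through the origin. Normalise the functions $\zeta_j$ of Section 2 to be real at the base point. They do not vanish, and they converge smoothly on compact sets to the corresponding function $\hat\zeta$ of $\hat f$.

Integrating \eqref{mono} over $S^2$ shows that its right hand side has integral $\SW(f_j(0))$. Since $\hat f$ is minimal, Fatou's lemma and \eqref{mono} give
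\[
\Delta\log|\hat\zeta|\ge0,\qquad2\int_{\hat\Sigma}\Delta\log|\hat\zeta|\,d\mu\le\SW_\infty .
\]
In the conformal parametrisation of the parabola by $\C$, we have $|\hat\zeta|\ge\frac12|\hat f|^2\ge c|z|^4$ for large $|z|$. If a subharmonic function on $\C$ is bounded below by $4\log|z|-c$, then its circular means show that its Laplacian has total mass at least $8\pi$. Hence $\SW_\infty\ge16\pi$, a contradiction.

\subsection*{Convergence}
So $\hat f$ is a Whitney sphere. After reparametrising, $f_j(0)\to\hat f$ in $C^\infty(S^2)$, and $\varepsilon_j:=\SE(f_j(0))\to0$. Take $\delta$ as in Lemma \ref{Lloj}, and small enough that $|A|\le2$ on the $C^4$ ball of radius $\delta$ about $\hat f$. Let $[0,T_j)$ be the maximal interval on which $f_j$ exists and stays in the open ball.

Then $M\le2$ on $[-\tau,T_j)$. By Corollary \ref{Csmooth}, all derivatives of the curvature are bounded on $[0,T_j)$, uniformly in $j$. Lemma \ref{Lloj} and \eqref{diss} give
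\[
\SE(f_j(t))\le\varepsilon_je^{-4\lambda t}
\]
with $\lambda>0$ independent of $j$. By \eqref{ham} and \eqref{sob}, $\vn{\nabla_{(k)}C^o}_\infty\le c_k\SE^{1/4}$ for every $k$. By \eqref{proj}, $\BL$ is a linear differential expression in $C^o$ whose coefficients are bounded together with all their derivatives. Thus
\begin{equation}\label{speed}
\vn{\nabla_{(k)}\partial_tf_j}_\infty\le c_k\,\varepsilon_j^{1/4}e^{-\lambda t}\qquad\text{on }[0,T_j).
\end{equation}
Inside the ball, the covariant and the fixed $C^4$ norms are uniformly equivalent. Integrating \eqref{speed} gives $\vn{f_j(t)-f_j(0)}_{C^4}\le c\,\varepsilon_j^{1/4}$.

Fix $j$ so large that this keeps $f_j$ within distance $\delta/2$ of $\hat f$. Then $T_j$ is the maximal time of existence, and it is infinite by Corollary \ref{Csmooth}. The same estimates show that all covariant derivatives of $\partial_tg$ decay exponentially. With \eqref{speed} this gives exponential convergence of $f_j(t)$ in every $C^k$, as in \cite[Section 14]{H82}. The limit is an immersion with $\SE=0$, and hence a Whitney sphere. Undoing the fixed rescaling proves the first part of Theorem \ref{Tmain}.

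\subsection*{Optimality}
As in \cite{B09}, we use rotational symmetry. Let $O(2)$ act on $S^2$ fixing the poles, and on $\C^2$ by real matrices. In polar coordinates $(s,\varphi)\in[0,\pi]\times S^1$, an equivariant immersion has the form
\[
f=\Gamma(s)(\cos\varphi,\sin\varphi),
\]
where $\Gamma$ is a regular curve in $\C$ which vanishes exactly at its endpoints. Every such immersion is Lagrangian.

The function $(\Gamma'/\Gamma)\sin s$ is continuous and non-zero on $[0,\pi]$, and equals $1$ and $-1$ at the two ends. Let $\alpha$ be its continuous argument with $\alpha(0)=0$. Then $\alpha(\pi)=n\pi$ for an odd integer $n$. By uniqueness the flow preserves the symmetry, and by continuity it preserves $n$.

In the conformal coordinate $x\in\R$ defined by $dx=|\Gamma'/\Gamma|\,ds$, we have $(\log\Gamma)_x=e^{i\alpha}$ and $\theta=2\arg\Gamma+\alpha$. Therefore
\begin{equation}\label{rot}
\SW(f)=\frac\pi2\int_\R(2\sin\alpha+\alpha_x)^2dx=4\pi+\frac\pi2\int_\R(4\sin^2\alpha+\alpha_x^2)\,dx\ge4\pi(1+|n|),
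\end{equation}
where the last step uses $4\sin^2\alpha+\alpha_x^2\ge4|\alpha_x\sin\alpha|$.

Conversely, take any smooth $\alpha(x)$ which equals $0$ near $-\infty$ and $3\pi$ near $+\infty$, and put $\Gamma=\exp\int e^{i\alpha}dx$. Near its two ends the resulting surface is a flat punctured disc, so it closes up to a smooth Lagrangian sphere with $n=3$. Let $\alpha$ increase from $0$ to $3\pi$ according to $\alpha_x=(4\sin^2\alpha+\delta^2)^{1/2}$, and extend it by constants. The last integral in \eqref{rot} is then at most
\[
2\int_0^{3\pi}(4\sin^2\alpha+\delta^2)^{1/2}d\alpha,
\]
which tends to $24$ as $\delta\to0$. Mollifying $\alpha$, we obtain $f_0$ with $n=3$ and $\SW(f_0)<16\pi+\varepsilon$. We may assume $\varepsilon\le8\pi$.

By \eqref{rot}, the flow of $f_0$ has $16\pi\le\SW_\infty<24\pi$. By Theorem \ref{Tgap}(i), no HW sphere has energy in this range, so the limit in Proposition \ref{Pblow} is not compact. Being complete with bounded second fundamental form, it has infinite area. Hence $\mu_{t_j}(S^2)M(t_j)^2\to\infty$, and Theorem \ref{Tmain} is proved. \qed

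\begin{proof}[Proof of Corollary \ref{Cknot}]
Suppose the lift of a Lagrangian sphere $f$ has a double point. Translating $f$ changes $\zeta$ by an affine function of $f$, so we may assume that $\zeta$ has $N\ge2$ zeros. In an isothermal coordinate centred at a zero,
\[
\zeta=\tfrac12e^{2u(0)}|z|^2+O(|z|^3).
\]
So the flux of $\nabla\log|\zeta|$ through a small circle about the zero tends to $4\pi$. Integrating \eqref{mono} outside these circles gives $\SW(f)\ge8\pi N\ge16\pi$.

If $\SW(f)<16\pi$, it follows that the lift is embedded at every time along the flow. By Theorem \ref{Tmain}, suitably normalised lifts converge smoothly to the standard unknot. Legendrian embeddings which are sufficiently close in $C^1$ are Legendrian isotopic, and the corollary follows.
\end{proof}

\appendix
\section{Computations in isothermal coordinates}

We prove Lemma \ref{Lconf}. Using \eqref{Cod}, abbreviate
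\[
p=\kappa_w+2u_w\kappa=a_z-2u_za,\qquad q=\sigma_z+2u_z\sigma=b_w-2u_wb .
\]

\begin{proof}[Proof of the first identity in \eqref{proj}]
Differentiating $V$ and using \eqref{G},
\begin{align*}
V_z&=2u_w(ab-\kappa\sigma)-(ab-\kappa\sigma)_w+bb_z+a\sigma_z+\sigma a_z\\
&=-aq-2u_w\kappa\sigma+(\kappa\sigma)_w+a(q-2u_z\sigma)+\sigma(p+2u_za)\\
&=2\sigma\kappa_w+\kappa\sigma_w .
\end{align*}
In the second line we used $a_w=b_z$.
\end{proof}

\begin{proof}[Proof of the second identity in \eqref{proj}]
Put $h=e^{-2u}a_w=\frac i8\Delta\theta$ and $r=\sigma_w-4u_w\sigma$. By \eqref{G},
\[
p_w=e^{2u}h_z-a^2b+a\kappa\sigma,
\]
and so
\[
(\partial_w-2u_w)p_w=e^{2u}h_{zw}-2aba_w-a^2q+\kappa\sigma a_w+a\sigma p+a\kappa r .
\]
We also have $S_w-4u_wS=bq+ar+\sigma a_w$. Substituting in \eqref{cov},
\begin{equation}\label{app}
e^{4u}\SD_f\kappa=e^{2u}h_{zw}-2aba_w-(a^2+\kappa b)q-(b^2+\sigma a)p .
\end{equation}

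Now let $\omega'dz+\omega''dw$ be the one-form whose divergence is taken in \eqref{EL}. Since $\nabla\theta=2e^{-2u}(\theta_w\partial_z+\theta_z\partial_w)$, its components are given by
\[
\tfrac i8\omega'=h_z-e^{-2u}(\kappa b^2+a^2b),\qquad\tfrac i8\omega''=h_w-e^{-2u}(\sigma a^2+ab^2).
\]
Its divergence is $\BL(f)=2e^{-2u}(\omega'_w+\omega''_z)$. Therefore
\begin{align*}
\tfrac i{32}e^{4u}\BL(f)=e^{2u}h_{zw}&-\tfrac12\big(b^2p+2\kappa bq+2aba_w+a^2q\big)\\
&-\tfrac12\big(a^2q+2\sigma ap+b^2p+2abb_z\big),
\end{align*}
which equals the right hand side of \eqref{app}.
\end{proof}

\end{document}
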